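\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
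\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Invariant subvarieties of meromorphic strata]{Finiteness of invariant subvarieties in strata of meromorphic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in any stratum of meromorphic differentials with a pole of order at least two, the algebraic $\GL_2^+(\R)$-invariant subvarieties have bounded degree. As a consequence they form finitely many families. For an arbitrary meromorphic stratum we show that invariant subvarieties have only finitely many algebraic monodromy groups on absolute cohomology.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary}

This paper proves a finiteness theorem for the action of $\GL_2^+(\R)$ on strata of meromorphic differentials. By an \emph{invariant subvariety} of a stratum we mean an irreducible closed algebraic subvariety which, near its smooth points, is cut out by homogeneous real linear equations in period coordinates. In holomorphic strata these are exactly the orbit closures \cite{EM,EMM,Fil}. Eskin, Filip and Wright \cite{EFW} showed that a holomorphic stratum contains finitely many of them, apart from loci of torus covers and analogues of the eigenform loci in genus two. Baldi and Urbanik \cite{BU} gave another proof using functional transcendence.

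Invariant subvarieties of meromorphic strata make up the boundary of orbit closures \cite{BDG}. M\"oller and Mullane \cite{MM} classified the two-dimensional ones in hyperelliptic components. They pointed out that other strata contain examples which do not come from covering constructions, and asked for an understanding comparable to that of the holomorphic case. Functional transcendence for meromorphic strata is taken up in \cite[\S9]{Bal}, but we know of no counterpart of the theorem of Eskin--Filip--Wright in the literature.

The obstacle is that the dynamical results on which that theorem rests fail when there are poles. Orbit closures are usually not linear, and real linear submanifolds need not be algebraic, by an example of Bakker and Mullane \cite[Appendix]{MM}. Invariant subvarieties can also move in continuous families, for instance when one imposes varying real linear conditions on the residues. The Zariski closure of such a family need not be linear. The appropriate finiteness statement is therefore a bound on the degree.

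\subsection{Results}

Our main result gives such a bound, in all dimensions and with no exceptional families.

\begin{thm}\label{main}
Let $\cH$ be a stratum of meromorphic differentials with a pole of order at least two, and fix a projective embedding of $\cH$. Then the invariant subvarieties of $\cH$ have bounded degree.
\end{thm}

\begin{cor}\label{families}
For $\cH$ as in the theorem, the invariant subvarieties form an $\R_{\mathrm{an},\exp}$-definable subset of a Chow variety. In particular they fall into finitely many connected families and finitely many homeomorphism types, and only finitely many of them admit no deformation as invariant subvarieties.
\end{cor}

The hypothesis on the poles cannot be dropped. In the holomorphic stratum $\cH(1,1)$ the eigenform loci have unbounded degree. In $\cH(1,1,-1,-1)$ so do the loci of forms $c\,df/f$ with $\operatorname{div}f=n(p-q)$. Part of the theorem does hold for simple poles, and it excludes any analogue of the eigenform loci.

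\begin{thm}\label{absolute}
Let $\cH$ be a stratum of differentials with at least one pole. The connected algebraic monodromy groups on $H^1(X,\Q)$ of the invariant subvarieties of $\cH$ lie in finitely many conjugacy classes under $\Sp(H^1(X,\Z))$.
\end{thm}

The main outside ingredient is the Ax--Schanuel theorem for period torsors of Bakker--Tsimerman \cite{BT}, which can be deduced from the definability of mixed period maps \cite{BBKT} and point counting, or from \cite{BCFN}. We apply it in the manner of \cite{BKU,BU}. It places invariant subvarieties of large degree inside varieties of bounded degree on which the periods of $\omega$ constrain the Hodge filtration.

We then rule out these constraints by flat geometry. On a surface with poles the imaginary parts of the periods can be changed at will \cite{Boi}, a freedom already exploited in \cite{MM}. Proposition \ref{ray} takes the place of the cylinder deformation theorem of \cite{Wri,BDG}, and Proposition \ref{strips} is an overcollapsing argument in the spirit of \cite{AW}. We do not obtain an explicit bound.

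\subsection{Outline}

In \S2 we fix notation and collect some Hodge theory. In \S3 we prove the results on flat surfaces. In \S4 we apply the Ax--Schanuel theorem. Theorem \ref{absolute} is proved in \S5, Theorem \ref{main} in \S6, and Corollary \ref{families} in \S7.

\section{Background on strata and Hodge theory}

\subsection{Strata}
(cf. \cite{BCGGM,Boi}.)

Let $\cH$ be a component of a stratum of differentials $(X,\omega)$, with a nonempty set $P$ of poles and a nonempty set $Z$ of zeros. Zeros of order $0$ are allowed. We assume that $(X,Z\cup P)$ is stable; the strata so excluded are trivial. Our theorems are insensitive to finite covers, so we label $Z$ and $P$ and add a level structure. Then $\cH$ is a smooth quasi-projective variety.

The groups $H^1(X\setminus P,Z;\Z)$ form an admissible graded-polarized variation of mixed Hodge structures on $\cH$. Let $\cV$ be the associated algebraic flat bundle, and let $V$ be its fiber, with real form $V_\R$. We trivialize $\cV$ on the universal cover $\widetilde\cH$. The class $[\omega]$ is an algebraic section of $\cV$, and its covariant derivative is an isomorphism $T\cH\cong\cV$. Thus $[\omega]:\widetilde\cH\to V$ is a local biholomorphism.

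The weight filtration is $W_0\subset W_1\subset V$, where $W_1=H^1(X,Z)$ and $W_1/W_0=H^1(X)$. The Hodge filtration has one nontrivial step $F_X$, which consists of the classes of forms with at most simple poles on $P$ and no other poles. We call a subspace $F\subset V$ \emph{polarized} if it defines with $W$ a graded-polarized mixed Hodge structure with the same Hodge numbers.

\subsection{Monodromy groups}\label{monodromy}
(cf. \cite{And} and \cite[\S2]{BT}.)

Let $S$ be a smooth irreducible variety mapping to $\cH$. Its \emph{monodromy group} $G\subset\GL(V)$ is the identity component of the Zariski closure of the image of $\pi_1(S)$. It is defined over $\Q$. Let $\fg$ be its complex Lie algebra, let $\bar G$ and $\bar\fg$ be their images on $H^1(X)$, and let $\fu=W_{-1}\fg$ be the kernel of $\fg\to\bar\fg$. By theorems of Deligne and Andr\'e:
\begin{itemize}
\item $\bar G$ is semisimple;
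\item $\fg$ is a mixed Hodge substructure of $\End V$ at every point of $S$;
\item on the universal cover of $S$, the subspace $F_X$ stays in one $G(\C)$-orbit.
\end{itemize}
The monodromy is integral, so $\bar G$ has no nontrivial $\Q$-quotient with compact real points. Hence \emph{a rational ideal of $\bar\fg$ containing all noncompact simple factors of $\bar\fg_\R$ is equal to $\bar\fg$.}

Note that $\fg W_0=0$ and $\fg V\subset W_1$, so that $\fg$ commutes with $W_{-2}\End V$. For $\xi\in\fu$ we have $\xi W_1\subset W_0$ and $\xi^2\in W_{-2}\End V$.

Now let $M$ be an invariant subvariety and $X_0$ a smooth point of $M$, with Hodge filtration $F_0$. We will always use the following notation:
\begin{itemize}
\item $T\subset V$ is the tangent space of $M$, which is defined over $\R$;
\item $H$ is the monodromy group of the smooth locus of $M$, and $\fh$ is its Lie algebra;
\item $O$ is the closure of $H(\C)F_0$ in the Grassmannian.
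\end{itemize}
The group $H$ preserves $T$ and $O$, and both are locally constant along $M$ in flat frames. Let $I^{p,q}$ be the Deligne bigrading at $F_0$ and put $L=I^{0,0}\oplus I^{0,1}$. Then $V=F_0\oplus L$ and $\fh=F^0\fh\oplus\fh^{-1}$, where $\fh^{-1}=\fh\cap\Hom(F_0,L)$.

\begin{lemma}\label{orbit}
The degree of $O$ is bounded in terms of $\dim V$. Every polarized $F\in O$ is of the form $e^aF_0$ with $a\in\fh^{-1}$. It is also of the form $e^{i\xi}hF_0$ with $\xi\in W_{-1}\fh_\R$ and $h\in H(\R)$.
\end{lemma}
\begin{proof}
The subspaces transverse to $L$ form an affine chart $\Hom(F_0,L)$. The irreducible variety $O$ contains the linear subspace $\fh^{-1}$ of this chart and has the same dimension, so it is the closure of $\fh^{-1}$. This bounds the degree. Polarized subspaces are transverse to $L$, which gives the second claim.

The subspace $e^aF_0$ is polarized exactly when the image of $a$ in $\bar\fh^{-1,1}$ has operator norm less than $1$. This unit ball is the Harish-Chandra realization of the symmetric domain of $\bar H$. After translating $F$ by an element of $H(\R)$ we may therefore assume that $a\in W_{-1}\fh$. Finally, every element of the unipotent group $\exp W_{-1}\fh$ is a product of some $e^{i\xi}$ with $\xi$ real and a real element.
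\end{proof}

\subsection{The conjugation operator}

Let $F$ be polarized and $v\in V_\R$. There is a unique $\eta\in F$ with $\re\eta\in v+W_0$ and $\im\eta\in W_1$. We define $J_F\in\End V_\R$ by
\[J_Fv=\im\eta .\]
For $F=F_X$ this is the passage from a harmonic form to its conjugate. Write $J_0=J_{F_0}$.

\begin{lemma}\label{J}
Let $\xi\in W_{-1}\End V_\R$, and let $g\in\GL(V_\R)$ preserve $W$ and the graded polarizations. If $F\in e^{i\xi}gO$ is polarized, then
\[J_F\in\xi+g(J_0+\fh_\R)g^{-1}.\]
\end{lemma}
\begin{proof}
For any polarized $F$ we clearly have $J_{gF}=gJ_Fg^{-1}$. With $v$ and $\eta$ as above,
\[e^{i\xi}\eta=\eta+i\xi v-\xi J_Fv-\tfrac12\xi^2v,\]
and the last two terms are real and lie in $W_0$. Hence $J_{e^{i\xi}F}=J_F+\xi$.

By Lemma \ref{orbit} it remains to see that $hJ_0h^{-1}-J_0\in\fh$ for $h\in H$. As $H$ is connected, it suffices to show that $J_0$ normalizes $\fh$. Write $F_0=e^{i\delta}F_1$, with $F_1$ split over $\R$ and $\delta\in W_{-2}\End V_\R$ \cite[Proposition 2.20]{CKS}. Then $J_0=J_{F_1}+\delta$. Since $\delta$ commutes with $\fh$, the latter is also a mixed Hodge substructure for $F_1$. The operator $J_{F_1}$ acts by $i(q-p)$ on the $(p,q)$-part for $F_1$, so it normalizes $\fh$.
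\end{proof}

\section{Flat surfaces with poles}

In this section we write $[\omega]=x+iy$ with $x,y\in V_\R$.

\subsection{Decompositions}\label{decomposition}
(cf. \cite{Str}, \cite[\S3.3]{Boi} and \cite[\S2.4]{HKK}.)

Suppose that $X$ has no vertical saddle connection. This holds after all but countably many rotations. The vertical separatrices then cut $X$ into half-planes and infinite strips, and the saddle connections crossing the strips form a basis of $H_1(X\setminus P,Z)$. Their periods may be changed arbitrarily as long as the real parts stay positive. We call the resulting family of surfaces the \emph{tube} of $X$. It contains a surface with periods $x+iy'$ for every $y'\in V_\R$, depending continuously on $y'$.

We say that $X$ has \emph{real residues} if the periods of $\omega$ around the poles are real, that is, if $y\in W_1$. Cut such a surface along its horizontal saddle connections and its \emph{rays}, by which we mean the horizontal separatrices tending to a pole. The pieces are:
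\begin{itemize}
\item half-planes, $2\mu-2$ of them for each pole of order $\mu\geq2$;
\item half-infinite cylinders, one for each simple pole;
\item infinite strips of finite width, whose number is bounded in terms of $\cH$;
\item cylinders and minimal domains of finite area.
\end{itemize}
The union $X_c$ of the pieces of the last kind is the \emph{compact part} of $X$. Let $X_s$ be the metric completion of the union of the strips, half-planes and rays. Its boundary consists of circles of horizontal saddle connections, some of which may be reduced to a zero. Half-planes and half-infinite cylinders contribute nothing to the periods of $\im\omega$. Hence
\[y=y_c+y_s,\]
where $y_c$ and $y_s$ are the classes of the restrictions of $\im\omega$ to $X_c$ and to the strips, extended by zero. Both lie in $W_1$.

Choose a saddle connection crossing each strip upwards, and call its period the \emph{holonomy} of the strip. Suppose that $X_c$ is empty. Then these saddle connections and the horizontal ones form a basis of $H_1(X\setminus P,Z)$. Nearby surfaces are glued from the same pieces, with their boundaries bent into broken lines. In this description the holonomies may be changed arbitrarily, provided the strips remain wide compared with the bending.

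\subsection{Vertical stretching}

\begin{lemma}\label{qc}
Let $X$ have real residues. For $t\geq2$, let $X_s(t\zeta)$ be obtained from $X_s$ by changing the holonomies of the strips to $t\zeta_j$, where the $\zeta_j$ lie in a fixed compact subset of the upper half-plane. Then there is an $O(\log t)$-quasiconformal map $X_s\to X_s(t\zeta)$ respecting the markings, which is an isometry on a fixed neighborhood of the boundary and is conformal on a fixed neighborhood of the poles.
\end{lemma}
\begin{proof}
Let $d$ be the distance to the boundary in $X_s(t\zeta)$, and let $\epsilon>0$ be a small constant. The set $\{d\leq\epsilon\}$ does not depend on $t$ or $\zeta$. The set $\{\epsilon\leq d\leq\epsilon t\}$ is a disjoint union of annuli, each uniformly bi-Lipschitz to the annulus with radii $\epsilon$ and $\epsilon t$ in a flat cone.

Rescale the remaining set $\{d\geq\epsilon t\}$ by $1/t$. The parameter $t$ then enters only through the lengths of the boundary saddle connections, which are divided by $t$. So these sets, with the poles filled in, form a family of bordered Riemann surfaces which extends continuously to $1/t=0$. By compactness they are uniformly quasiconformal to a fixed one, by maps which are conformal near the poles and uniformly bi-Lipschitz on the border. It remains to stretch the annuli radially, which has dilatation $O(\log t)$.
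\end{proof}

\begin{lemma}\label{periods}
Fix $X$ and a neighborhood $B$ of $Z$. Let $f:X\to X'$ be $\kappa$-quasiconformal, and let $\rho$ be a closed $L^2$ form on the compact surface $X'$ which is holomorphic on $f(B)$. Then the class of $f^*\rho$ in $H^1(X,Z)$ is $O(\kappa^{1/2}\|\rho\|)$.
\end{lemma}
\begin{proof}
We have $\|f^*\rho\|\leq\kappa^{1/2}\|\rho\|$. By Fubini and Cauchy--Schwarz, there are small circles in $B$ around the zeros, and arcs joining them which represent a basis of $H_1(X,Z)$, along which $\int|f^*\rho|=O(\|f^*\rho\|)$. The maximum principle bounds the oscillation of a primitive inside each circle by its oscillation on the circle.
\end{proof}

\begin{prop}\label{ray}
Let $X$ have real residues, and let $J_t$ be the conjugation operator of $(X_t,\omega_t)=\diag(1,t)\cdot(X,\omega)$. As $t\to\infty$,
\[t^{-1}J_tx\to y_c\qquad\text{and}\qquad t^{-1}J_ty_s\to0 .\]
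\end{prop}
\begin{proof}
Let $f_t:X\to X_t$ be the map of Lemma \ref{qc} on $X_s$ and the affine map elsewhere. The two agree on horizontal saddle connections, so $f_t$ is $O(t)$-quasiconformal.

Choose a smooth form $\alpha=\re\omega+d\phi$ on $X_s$, with $\phi$ vanishing on the boundary, such that $\alpha=\omega$ near the boundary and $\alpha$ is meromorphic with at most a simple pole near each pole. This is possible because the boundary is horizontal. Let $\alpha_t$ be the closed form on $X_t$ which equals $(f_t^{-1})^*\alpha$ on $f_t(X_s)$ and $\omega_t$ elsewhere. Then
\[[\alpha_t]=x+ity_c .\]
The form $\alpha_t$ is meromorphic outside the image of a fixed compact subset of the interior of $X_s$. On that subset $f_t$ is $O(\log t)$-quasiconformal, so $\|\alpha_t^{0,1}\|^2=O(\log t)$.

Let $\eta_t\in F_{X_t}$ be the form which defines $J_tx$, and put $\rho=\alpha_t-\eta_t$. Then $\rho$ has no poles and its real part is exact. Hence $\int\rho\wedge\bar\rho=0$, and
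\[\|\rho\|^2=2\|\rho^{0,1}\|^2=2\|\alpha_t^{0,1}\|^2=O(\log t).\]
Lemma \ref{periods} gives $ty_c-J_tx=\im[\rho]=O(\sqrt{t\log t})$.

The class $y_s$ is represented by a real closed form with compact support in the interior of $X_s$. Take this form as $\alpha$ and extend $\alpha_t$ by zero. The same argument gives $J_ty_s=O(\sqrt{t\log t})$.
\end{proof}

\subsection{Removing the compact part}

\begin{prop}\label{strips}
Suppose that $\cH$ has a pole of order at least two. Let $\cC$ be a set of surfaces in $\cH$ with real residues such that:
\begin{enumerate}
\item $\cC$ is stable under horizontal shears;
\item if $X\in\cC$ has no vertical saddle connection and $\epsilon>0$, then $\cC$ contains the surface in the tube of $X$ with periods $x+i(y_s-\epsilon y_c)$.
\end{enumerate}
Then every member of $\cC$ with the largest number of strips has empty compact part.
\end{prop}
\begin{proof}
Suppose that $X\in\cC$ has the largest number of strips and that $X_c\neq\varnothing$. Since $X$ is connected and has a half-plane, there is a chain of pieces $\Phi_0,\dots,\Phi_r$ with the following properties. The piece $\Phi_0$ is a strip or a half-plane, and the others are half-infinite cylinders. Consecutive pieces share a saddle connection, and $\Phi_r$ shares a saddle connection $\sigma$ with $X_c$. Choose $X$ and the chain so that $r$ is minimal. By symmetry we may assume that $\Phi_r$ lies above $\sigma$.

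Triangulate the closure of $X_c$ by saddle connections, and consider the triangle below $\sigma$. After a shear, its third vertex lies vertically below an interior point of $\sigma$, and $X$ has no vertical saddle connection. Let $X^\tau$ be the surface in the tube of $X$ with periods $x+i(y_s+\tau y_c)$.

For $\tau>0$, the surface $X^\tau$ is obtained by scaling $X_c$ vertically by $\tau$. In $X^0$ the vertical segments of $X_c$ are collapsed. The other pieces are unchanged, except that some zeros have landed on their boundaries as new vertices. At least one has landed in the interior of $\sigma$. For small $\epsilon>0$, the surface $X^{-\epsilon}$ is glued from the same pieces with bent boundaries. The old vertices of each piece stay in place, and a new vertex which came from vertical distance $d>0$ is pushed a distance $\epsilon d$ into the piece.

Each bent piece contains a maximal strip, half-plane or half-infinite cylinder, bounded by the horizontal lines through its innermost vertices. These account for all half-planes and half-infinite cylinders of $X^{-\epsilon}$. They also account for all its strips, because $X^{-\epsilon}\in\cC$. What remains of the bent pieces therefore lies in the closure of the compact part of $X^{-\epsilon}$. This applies to the nonempty region of $\Phi_r$ below the highest vertex of its lower boundary.

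If $r=0$, this region runs along a ray and has infinite area, which is absurd. If $r>0$, then by minimality $\Phi_0,\dots,\Phi_{r-1}$ share no saddle connection with $X_c$, so they are not bent. The saddle connection between $\Phi_{r-1}$ and $\Phi_r$ now borders the compact part. Thus $X^{-\epsilon}$ has a shorter chain, a contradiction.
\end{proof}

\section{Envelopes of invariant subvarieties}

\subsection{Ax--Schanuel}

Let $S$ be a smooth irreducible variety mapping to $\cH$, with monodromy group $G$. Consider the bundle of isomorphisms $\cV_s\to V$ over $S$. The Zariski closure of its flat leaf through the identity is the \emph{period torsor} $\Pi\to S$. It is a torsor under the full Zariski closure $G'$ of the monodromy, whose identity component is $G$. We need the following special case of \cite[Theorem 1.1]{BT}.

\begin{thm}[Bakker--Tsimerman]\label{AS}
Let $U\subset S$ be a germ of a complex submanifold which is Zariski dense in $S$. The Zariski closure in $\Pi$ of a flat lift of $U$ has dimension at least $\dim U+\dim G$.
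\end{thm}

\subsection{Envelopes}

Let $M$ be an invariant subvariety of dimension $m$. Using the Chow form of $O$, we regard $(T,O)$ as a point of a $\GL(V)$-variety $Y$, the product of a Grassmannian and a projective space. By Lemma \ref{orbit}, finitely many $Y$ suffice for all $M$.

Form the algebraic flat bundle over $\cH$ with fiber $Y$. Let $\cY$ be the subvariety of triples $(X,T',O')$ with $[\omega]\in T'$. In flat frames it has a developing map
\[\delta(X,T',O')=([\omega],T',O')\in V\times Y,\]
which is an immersion. Moving $[\omega]$ inside $T'$ while keeping $(T',O')$ flat defines an algebraic foliation of rank $m$ on $\cY$. The smooth locus of $M$ lifts to a connected open subset $L_M$ of a leaf.

\begin{defn}
An \emph{envelope} of $M$ is a smooth irreducible locally closed subvariety $S\subset\cY$, with monodromy group $G$, such that:
\begin{enumerate}
\item $S$ contains the complement of a proper analytic subset of $L_M$;
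\item $\delta$ is a local biholomorphism from the universal cover of $S$ to
\[\{(gv,gT,gO):g\in G(\C),\ v\in T\};\]
\item $F_X\in O'$ for all $(X,T',O')\in S$.
\end{enumerate}
\end{defn}

By (1) we have $H\subset G$. If $H=G$, then $\dim S=m$ by (2), and $M$ is the closure of the image of $S$ in $\cH$.

\begin{prop}\label{envelopes}
Every sequence of invariant subvarieties has a subsequence $(M_i)$ with envelopes $S_i$ which are fibers of a single morphism $R^\circ\to B$, where $R^\circ\subset\cY$ is locally closed. The monodromy groups of the $S_i$ are conjugate under the monodromy of $\cH$.
\end{prop}
\begin{proof}
Pass to a subsequence on which $Y$ is constant. By Noetherianity we may assume that the Zariski closure $R$ of $\bigcup L_{M_i}$ is irreducible, and that every infinite subfamily is dense in $R$. The foliation is tangent to $R$, and the closed condition $F_X\in O'$ holds on $R$.

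By Bonnet's theorem on first integrals \cite{Bon}, there is a dense open $R^\circ\subset R$ and a morphism $\pi:R^\circ\to B$ which is constant on leaves, and whose very general fiber is irreducible and contains a Zariski dense leaf. After shrinking, $R^\circ$ and $\pi$ are smooth, and $\pi$ is a topological fibration with connected fibers. The monodromy Lie algebras $\fg$ of the fibers then form a local subsystem of $\End\cV$ on $R^\circ$. It spans an algebraic subbundle, since $\cV$ has regular singularities.

Let $S$ be a fiber containing a dense leaf, along which $(T',O')$ takes the value $p_0\in Y$. Let $\Pi_0\subset\Pi$ be the Zariski closure of a flat lift of a germ of this leaf. Every frame in $\Pi_0$ carries the tautological pair $(T',O')$ to $p_0$. The fibers of $\Pi_0\to S$ therefore have dimension at most that of the stabilizer of $p_0$ in $G$. By Theorem \ref{AS},
\[\dim S\geq m+\dim Gp_0 .\]
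On the other hand $\Pi_0$ dominates $S$. Over a dense open subset of $S$, the immersion $\delta$ thus takes values in the manifold
\[\{(v,T',O'):(T',O')\in G'p_0,\ v\in T'\},\]
whose dimension is $m+\dim Gp_0$. So $\delta$ is a local biholomorphism to this manifold. At a general point $s\in S$ we get
\begin{equation}\label{tangent}
d\delta(\ker d\pi_s)=T'+\fg\cdot\delta(s).
\end{equation}

Condition \eqref{tangent} is constructible, and it holds on a Zariski dense subset of $R^\circ$. Shrinking $R^\circ$ again, we may assume that it holds everywhere. This does not change the monodromy of the nonempty fibers. All but finitely many $L_{M_i}$ meet $R^\circ$, and then the connected set $L_{M_i}\cap R^\circ$ lies in a fiber $S_i$. By \eqref{tangent} this fiber is an envelope.
\end{proof}

\subsection{Analytic continuation}\label{continuation}

Let $S$ be an envelope of $M$. Choose the base point $X_0\in L_M\cap S$ to have no vertical saddle connection, which is possible because $M$ is invariant under rotations. Put $x_0=\re[\omega_0]\in T_\R$. Let $\cD$ be the connected component of
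\[\{(X,g,v)\in\widetilde\cH\times G(\C)\times T:[\omega]=gv\}\]
which contains $(X_0,1,[\omega_0])$. It is a complex manifold, locally biholomorphic to $G(\C)\times T$. We have
\begin{equation}\label{relation}
F_X\in gO\qquad\text{for all }(X,g,v)\in\cD .
\end{equation}
Indeed, this closed analytic condition holds near the base point by the definition of an envelope. Any path of surfaces which starts in $\cD$, and whose periods are written continuously in the form $gv$, stays in $\cD$. For example, moving in the tube of $X_0$ we reach a point $(X,1,x_0)\in\cD$.

\section{Proof of Theorem \ref{absolute}}

By Proposition \ref{envelopes}, it suffices to prove the following.

\begin{prop}\label{pure}
If $G$ is the monodromy group of an envelope of $M$, then $\bar G=\bar H$.
\end{prop}
\begin{proof}
Give $H^1(X_0)=H^{1,0}\oplus H^{0,1}$ its Hodge metric, and let $q(v)=|v^{1,0}|^2-|v^{0,1}|^2$ be the Hermitian intersection form. An element $a\in\bar\fg^{-1,1}$ is a map $H^{1,0}\to H^{0,1}$. Its complex conjugate is its adjoint $a^*$, so $aa^*a=\frac12[[a,a^*],a]$ lies in $\bar\fg^{-1,1}$.

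Let $b$ be an extreme point of the closed unit ball of $\bar\fg^{-1,1}$ for the operator norm. We claim that $b\in\bar\fh$. Looking at singular values, we see that $b\pm\frac12(b-bb^*b)$ lie in the ball. So $b=bb^*b$, which means that $b$ is an isometry on a subspace $I\subset H^{1,0}$ and vanishes on its orthogonal complement. Put
\[n=b-b^*+[b^*,b]\in i\bar\fg_\R .\]
Write a vector as $v=u+bu'+v''$, with $u,u'\in I$ and $v''\perp I\oplus bI$, and set $\Delta(v)=u-u'$. Then $nv=\Delta(v)+b\Delta(v)$. Hence $n^2=0$, and for real $t$,
\begin{equation}\label{growth}
\Delta(e^{tn}v)=\Delta(v),\qquad q(e^{tn}v)=q(v)+2t|\Delta(v)|^2 .
\end{equation}

Lift $n$ to a Levi subalgebra of $\fg$ defined over $\R$. As a module over it $V$ is isomorphic to $\Gr^WV$, so the lift still has square zero. The vector $e^{-tn}x_0=x_0-tnx_0$ has real part $x_0$. It is therefore the period vector of a surface $X_t$ in the tube of $X_0$, for every real $t$. By \eqref{relation} we have $e^{tn}F_{X_t}\in O$, and by \eqref{growth} this subspace is polarized for $t>0$. By Lemma \ref{orbit}, the subspace it induces in $H^1$ is the graph of some $a_t\in\bar\fh^{-1,1}$ of norm less than $1$.

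On this graph $q\geq2t|\Delta|^2$, again by \eqref{growth}. Since $\Delta(w+a_tw)=b^*(b-a_t)w$, any limit point $a\in\bar\fh^{-1,1}$ of $a_t$ as $t\to\infty$ satisfies $b^*(a-b)=0$. So the image of $c=a-b$ is orthogonal to $bI$. As $\|a\|\leq1$ and $b$ is isometric on $I$, the map $c$ vanishes on $I$. It follows that $\|b\pm c\|\leq1$. Since $b$ is extreme we get $c=0$, which proves the claim.

The extreme points span $\bar\fg^{-1,1}$. Hence $\bar\fh$ contains $\bar\fg^{-1,1}$ and $\bar\fg^{1,-1}$, and with them all noncompact simple factors of $\bar\fg_\R$. The largest ideal of $\bar\fg$ contained in $\bar\fh$ is rational, so it equals $\bar\fg$ by \S\ref{monodromy}.
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on $\cH$ has a pole of order at least two. The images in $\cH$ of the fibers of a fixed morphism $R^\circ\to B$ have closures of bounded degree. By Proposition \ref{envelopes}, the theorem therefore follows from the next statement.

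\begin{thm}\label{equal}
If $G$ is the monodromy group of an envelope $S$ of $M$, then $G=H$.
\end{thm}

We keep the notation of \S\ref{continuation}. By Proposition \ref{pure} we have $\fg=\fh+\fu$.

\subsection{Directions of square zero}

\begin{prop}\label{isotropic}
If $\xi\in\fu_\R$ and $\xi^2x_0\in T$, then $\xi\in\fh$.
\end{prop}
\begin{proof}
Let $K=\{k\in T\cap W_1:\xi k\in T\}$. This space is defined over $\R$ and contains $T\cap W_0$. Hence $\xi K\subset K$, $\xi^2x_0\in K$, and
\begin{equation}\label{affine}
e^{z\xi}(x_0+K)=x_0+z\xi x_0+K\qquad(z\in\C).
\end{equation}

Suppose first that $\xi x_0\in K$. Then $x_0\in e^{it\xi}T$ for all real $t$. By \eqref{relation} and Lemma \ref{J}, the conjugation operator of the surface with periods $x_0$ lies in $t\xi+J_0+\fh_\R$ for all $t$. So $\xi\in\fh$.

We now assume that $\xi x_0\notin K$ and derive a contradiction. Let $\cC$ be the set of surfaces which occur in points $(X,e^{z\xi},v)\in\cD$ with $v\in x_0+K$ and $z\notin\R$. They have real residues. The set $\cC$ is nonempty, since the tube of $X_0$ contains a surface with periods $x_0+i\xi x_0$. By \eqref{affine}, it is stable under horizontal shears and under $\diag(1,t)$.

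Take such a point, with $z=\lambda+i\tau$ and $[\omega]=x+iy$, and put $g=e^{\lambda\xi}$. By \eqref{affine},
\[x\in gT,\qquad y\in\tau\xi x_0+K=\tau\xi x+K,\qquad K\subset gT .\]
The surface $\diag(1,t)\cdot X$ corresponds to the parameter $\lambda+it\tau$. By \eqref{relation} and Lemma \ref{J}, its conjugation operator satisfies
\[J_t\in t\tau\xi+g(J_0+\fh_\R)g^{-1}.\]
The algebra $g\fh g^{-1}$ preserves $gT$. Applying $J_t/t$ to $x$ and using Proposition \ref{ray}, we get $y_c\in\tau\xi x+gT$, and so $y_s\in gT$. Applying $J_t/t$ to $y_s$, we then get
\[\xi y_s\in gT\cap W_0=T\cap W_0 .\]
Hence $y_s=g^{-1}y_s+\lambda\xi y_s$ lies in $T$, and in fact in $K$.

Thus $y_c\in\tau\xi x_0+K$, and in particular $y_c\neq0$. So every member of $\cC$ has a nonempty compact part. Moreover the periods $x+i(y_s-\epsilon y_c)$ have the form \eqref{affine} for all real $\epsilon$, with parameter $\lambda-i\epsilon\tau$. So $\cC$ satisfies both hypotheses of Proposition \ref{strips}, and we have a contradiction.
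\end{proof}

\subsection{Reduction to a constant abelian variety}

Proposition \ref{isotropic} gives $W_{-2}\fg\subset\fh$. Let $\fs$ be a Levi subalgebra of $\fh$ defined over $\Q$. It is also a Levi subalgebra of $\fg$. Suppose that $\xi\in\fu_\R$ is an eigenvector of an element of $\fs_\R$, with nonzero real eigenvalue. Since $\xi^2$ commutes with $\fs$, we have $\xi^2=0$, so $\xi\in\fh$. The noncompact simple factors of $\fs_\R$ therefore act trivially on $\fg/\fh=\fu/(\fu\cap\fh)$. By \S\ref{monodromy}, so does $\fs$. As $[\fu,\fu]\subset W_{-2}\fg$, we conclude that
\[\fh\supset[\fg,\fg]+W_{-2}\fg .\]

Thus $H$ is normal in $G$, and $E=G/H\cong\fg/\fh$ is a vector group. It carries a polarizable Hodge structure of type $\{(-1,0),(0,-1)\}$. Let $\beta:G\to E$ be the projection. The stabilizer of $T$ in $G$ is defined over $\R$ and contains $H$, so it equals $H$ by Proposition \ref{isotropic}.

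Replace $S$ by a finite \'etale cover whose monodromy lies in $G$. The Hodge structure on $E$ is then constant over $S$, and the image $\Lambda$ of the monodromy in $E_\Q$ is a lattice. Put
\[A=E_\C/(F^0E+\Lambda),\qquad A^\natural=E_\C/\Lambda .\]
Then $A$ is an abelian variety. We give $A^\natural$ the algebraic structure of the universal vector extension of $A$. Every regular function on $A^\natural$ is constant \cite{Bri}.

\begin{lemma}\label{algebraic}
The points $(X,\beta(g))$, for $(X,g,v)\in\cD$, lie in an irreducible algebraic subvariety $\Xi\subset\cH\times A^\natural$ of dimension $\dim T+\dim E$.
\end{lemma}
\begin{proof}
On the universal cover of $S$ write $T'=gT$. Then $\beta(g)$ is well defined, and it descends to a holomorphic map $\beta:S\to A^\natural$. It suffices to show that this map is algebraic. We can then take for $\Xi$ the closure of the image of $S$, and conclude by analytic continuation on $\cD$.

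Since $F_X\in gO$, the projection $\nu:S\to A$ of $\beta$ is the mixed period map of $S$ taken modulo $H$. It is definable by \cite{BBKT}, hence algebraic by the definable Chow theorem \cite{PS}. Concretely, up to isogeny and translation, $\nu$ is a combination of the Abel--Jacobi images of the zeros and poles in the fixed part of the Jacobian.

The covariant derivative of the algebraic subbundle $T'\subset\cV$ is the image of $d\beta$ under the injective algebraic bundle map $E\otimes\cO_S\to\Hom(T',\cV/T')$. So $d\beta$ is an algebraic form. If $\iota$ is a Zariski local section of $A^\natural\to A$, then $\beta-\iota\circ\nu$ is a single-valued holomorphic function with values in $F^0E$ whose differential is algebraic. Such a function is algebraic.
\end{proof}

\subsection{A surface with the largest number of strips}

Put $K_0=T\cap W_1$. Let $\cC$ now be the set of surfaces which occur in points $(X,g,v)\in\cD$ with $g\in G(\R)$ and $v\in x_0+K_0$. For such a point, \eqref{relation}, Lemma \ref{J} and Proposition \ref{ray} give $y_c\in gK_0$. So $\cC$ satisfies the hypotheses of Proposition \ref{strips}.

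Fix a point $(X_1,g_1,v_1)$ of this kind with the largest number of strips. Then $X_1$ has no compact part. Let $\Sigma$ be its set of horizontal saddle connections, which we view as linear forms on $V$.

\begin{lemma}\label{vanish}
Every $\sigma\in\Sigma$ vanishes on $gK_0$ for all $g\in G(\C)$.
\end{lemma}
\begin{proof}
Let $g\in G(\R)$ be close to $g_1$, and let $k\in K_0$ be real and small. The surface near $X_1$ with periods $g(v_1+ik)$ belongs to $\cC$. The strips of $X_1$ persist on it. So it has no other strips and, by Proposition \ref{strips}, no compact part. The imaginary part $g(\im v_1+k)$ of its period vector is therefore a combination of the classes dual to the central lines of the strips of $X_1$. These classes vanish on $\Sigma$. The pairs $(g,\im v_1+k)$ are Zariski dense in $G\times K_0$.
\end{proof}

Since $Hx_0\subset x_0+K_0$, the lemma shows that for $v\in x_0+K_0$ the period $\sigma(gv)$ depends only on $\beta(g)$. It is a polynomial $\ell_\sigma$ on $E$.

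\begin{lemma}\label{constant}
The polynomials $\ell_\sigma$ are constant.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a connected component of the union of the saddle connections in $\Sigma$. Take the pieces of $X_1$ adjacent to $\Gamma$, replace each adjacent side of a strip by a half-plane, and glue them along $\Gamma$ and its rays as in $X_1$. We obtain a flat surface $X^-$ in some stratum $\cH^-$. It has a pole $p$ of order $\mu\geq2$, for otherwise $X_1$ would consist of half-infinite cylinders. The edges of $\Gamma$ give period coordinates on $\cH^-$. For $\beta$ near $\beta(g_1)$, let $X^-(\beta)$ be the surface with periods $\ell_\sigma(\beta)$. Let $N\subset\cH^-\times A^\natural$ be the Zariski closure of the set of points $(X^-(\beta),\beta)$.

\emph{Step 1: $\dim N=\dim E$.}
Let $(g,k)\in G(\C)\times K_0$ be close to $(g_1,\im v_1)$, and let $t\geq1$. By Lemma \ref{vanish} and \S\ref{decomposition}, there is a surface $X(g,k,t)$ with periods $g(\re v_1+itk)$, glued from bent pieces of $X_1$. These surfaces come from points of $\cD$. The image of $\cD$ is locally a branch of $\Xi$, and the condition $v\in x_0+K_0$ only fixes the residues, which are algebraic functions. So the Zariski closure $\Xi_0$ of the set of points $(X(g,k,t),\beta(g))$ has dimension $\dim K_0+\dim E$. If $K_0=0$, then $X_1$ has no strips, so $X^-=X_1$ and $N=\Xi_0$.

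Suppose that $K_0\neq0$. Then $X_1$ has a strip, by Lemma \ref{vanish}. As $t\to\infty$, the annuli in the proof of Lemma \ref{qc} become infinitely long, and $X(g,k,t)$ converges to a stable pointed curve. One of its components is $X^-(\beta(g))$, and on it $\omega$ converges to the given differential. The forms $\omega/t$ converge to a differential supported on the components glued from the strips and half-planes of $X_1$, with the saddle connections in $\Sigma$ collapsed. The holonomies of its strips are the periods of $igk$.

Fix a zero $z$ on $\Gamma$. Let $\cB$ be the moduli space of the following data: a stable pointed curve, a stable differential with poles bounded by those of $\cH$ taken up to scale, and a value for the leading coefficient of $\omega$ at $z$. Then $\cH$ maps quasi-finitely to $\cB$, and the limits above lie in the boundary of the image of $\Xi_0$ in $\cB\times A^\natural$. They depend holomorphically on $(g,k)$, and they locally determine $\beta(g)$ and the line through $gk$. They thus depend on $\dim\Xi_0-1$ parameters, and they fill an open subset of an irreducible component $D$ of the boundary.

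On a finite cover of $D$, the component containing $z$ and the leading coefficient at $z$ define a rational map to $\cH^-\times A^\natural$. On an open set this map is $(X^-(\beta),\beta)$, so it has rank $\dim E$. Its image is dense in $N$, which proves Step 1.

\emph{Step 2: a bound at the pole.}
Let $\psi$ be the cotangent line at $p$, on the moduli space of stable pointed curves associated to $\cH^-$. The leading coefficient $c$ of $\omega$ at $p$ is a section of $\psi^{1-\mu}$ over $\cH^-$. Consider a punctured algebraic arc in the smooth locus of $N$ whose projection to $A^\natural$ converges. We claim that $c$ is bounded along it, in a frame of $\psi$ at the limit stable curve.

By analytic continuation, the periods of $\omega$ on the universal cover of the smooth locus of $N$ are the functions $\ell_\sigma(\beta)$. So they are bounded along the arc. Suppose that $c\to\infty$. Then all periods of $\omega/c$ tend to $0$.

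We use the description of limits of differentials in \cite{BCGGM}. On each component of the limit curve a rescaling of $\omega$ converges to a nonzero form, whose zeros and poles lie at marked points and nodes. On the component $C$ containing $p$, this form is $\omega_C=\lim\omega/c$. Its periods along loops vanish, so $\omega_C=df$ for a meromorphic function $f$.

If the form on a component is holomorphic at a node, then the form on the other branch has a pole of order at least two, and $\omega$ has strictly smaller scale there. By a degree count, a stable component with such a pole contains a zero in $Z$, or a node at which its own form is holomorphic. So from any node of $C$ at which $f$ is finite, we can descend to a point of $Z$ along a path on which the integral of $\omega/c$ tends to $0$.

It follows that $f$ takes a single finite value at the marked points and nodes of $C$. All critical points of $f$ are among these points, so $f$ is branched over at most two values. Hence $C$ is rational and $f$ is a power of a coordinate, up to a constant. But then $C$ has at most two marked points and nodes. This contradicts stability and proves the claim.

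\emph{Step 3: conclusion.}
Let $N'$ be the closure of the image of $N$ in the moduli space of stable pointed curves. Any section $\tau$ of $\psi^{j(\mu-1)}$ on $N'$ gives a regular function $\tau c^j$ on $N$. By Step 1, $N$ is dominant and generically finite over $A^\natural$. By Step 2, the coefficients of the characteristic polynomial of $\tau c^j$ over $\C(A^\natural)$ have no poles on $A^\natural$. They are therefore constant, and so is $\tau c^j$.

In particular the ratio of any two such sections is constant. But $\psi$ is big on every subvariety which meets the locus of smooth curves \cite[Theorem 0.4]{Kee}. So $N'$ is a point, and then $c$ is constant as well. Hence $X^-(\beta)$ does not depend on $\beta$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{equal}]
Let $\xi\in\fu_\R$. We must show that $\xi\in\fh$. Write $x_1+iy_1$ for the period vector of $X_1$, and fix a large constant $C$. For $t\geq0$ and $s\geq\max(1,Ct)$ consider the vector
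\[e^{it\xi}(x_1+isy_1)=\Bigl(x_1-\tfrac{t^2}{2}\xi^2x_1-st\,\xi y_1\Bigr)+i\,(sy_1+t\xi x_1).\]
By Lemma \ref{constant} it takes the same values on $\Sigma$ as $x_1$, and it gives every strip a positive width. So it is the period vector of a surface obtained from $X_1$ by changing the holonomies of the strips, and these surfaces come from points of $\cD$. Let $X(t)$ be the one with $s=Ct$, and let $J_t$ be its conjugation operator. By \eqref{relation} and Lemma \ref{J}, and since $H$ is normal,
\begin{equation}\label{last}
J_t\in t\xi+g_1J_0g_1^{-1}+\fh_\R .
\end{equation}

The strips of $\diag(1,t)\cdot X(t)$ have holonomies $t^2\zeta_j$, with the $\zeta_j$ in a compact subset of the upper half-plane. By Lemma \ref{qc}, the surface $X(t)$ is therefore $O(t\log t)$-quasiconformal to $X_1$.

Let $u$ be a real vector in the space $W_1^{\fs}$ of $\fs$-invariants. Its image in $H^1$ lies in the fixed part of $\bar G$, where the Hodge structure is constant. So the holomorphic form on $X(t)$ which defines $J_tu$ has constant norm. Lemma \ref{periods} gives $J_tu=O(\sqrt{t\log t})$. Dividing \eqref{last} by $t$, we see that some element of $\xi+\fh_\R$ annihilates $W_1^{\fs}$.

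Let $\xi'$ be the $\fs$-invariant component of this element. It lies in $\fu_\R$, it annihilates $W_1^\fs$, and $\xi'-\xi\in\fh$ because $[\fs,\fg]\subset\fh$. Now $\xi'V^\fs\subset W_1^\fs$ and $V=V^\fs+W_1$, so $\xi'^2=0$. By Proposition \ref{isotropic} we get $\xi'\in\fh$, and hence $\xi\in\fh$.
\end{proof}

\section{Families of invariant subvarieties}

\begin{proof}[Proof of Corollary \ref{families}]
By Theorem \ref{main}, the closures of the invariant subvarieties lie in a Chow variety of finite type. An irreducible closed subvariety $M\subset\cH$ is invariant if and only if, at each smooth point, its tangent space contains $[\omega]$ and is a real subspace of $\cV$. Indeed, a holomorphic Gauss map with real values is locally constant in flat frames.

The isomorphism $T\cH\cong\cV$ is algebraic. The real structure of $\cV$ is definable in $\R_{\mathrm{an},\exp}$, because the flat and algebraic definable structures on $\cV$ agree \cite[Theorem 1.2]{BM}. So the invariant subvarieties form a definable set. A definable set has finitely many connected components, and in particular finitely many isolated points. The members of an algebraic family have finitely many homeomorphism types.
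\end{proof}

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem{AW} P. Apisa and A. Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023), 657--726.

\bibitem{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{Compactification of strata of Abelian differentials}, Duke Math. J. 167 (2018), 2347--2416.

\bibitem{BBKT} B. Bakker, Y. Brunebarbe, B. Klingler and J. Tsimerman, \emph{Definability of mixed period maps}, J. Eur. Math. Soc. 26 (2024), 2191--2209.

\bibitem{BM} B. Bakker and S. Mullane, \emph{Definable structures on flat bundles}, arXiv:2201.02144.

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

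\bibitem{Bal} G. Baldi, \emph{What makes an algebraic curve special?}, arXiv:2502.06366.

\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024), 441--487.

\bibitem{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

\bibitem{BDG} F. Benirschke, B. Dozier and S. Grushevsky, \emph{Equations of linear subvarieties of strata of differentials}, arXiv:2011.11664.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{Boi} C. Boissy, \emph{Connected components of the strata of the moduli space of meromorphic differentials}, Comment. Math. Helv. 90 (2015), 255--286.

\bibitem{Bon} P. Bonnet, \emph{Minimal invariant varieties and first integrals for algebraic foliations}, Bull. Braz. Math. Soc. 37 (2006), 1--17.

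\bibitem{Bri} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra 321 (2009), 934--952.

\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986), 457--535.

\bibitem{EFW} A. Eskin, S. Filip and A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018), 281--313.

\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018), 95--324.

\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015), 673--721.

\bibitem{Fil} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016), 681--713.

\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017), 247--318.

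\bibitem{Kee} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999), 253--286.

\bibitem{MM} M. M\"oller and S. Mullane, \emph{Teichm\"uller curves in hyperelliptic components of meromorphic strata}, with an appendix by B. Bakker and S. Mullane, arXiv:2305.03309.

\bibitem{PS} Y. Peterzil and S. Starchenko, \emph{Complex analytic geometry and analytic-geometric categories}, J. Reine Angew. Math. 626 (2009), 39--74.

\bibitem{Str} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{Wri} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015), 413--438.

\end{thebibliography}

\end{document}
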